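\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\cost}{cost}

\title{Polynomial-Time Quantum Codes with Near-Optimal\\ Block Length Over All Quantum Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every finite-dimensional quantum channel $\cN$, every input state $\sigma$ and every $\alpha>0$, we construct quantum error-correcting codes of block length $N$ and rate
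\[ I_c(\sigma,\cN)-O(N^{-1/2+\alpha}), \]
where $I_c$ is the coherent information, whose encoder and decoder are circuits of size $\mathrm{poly}(N)$. The codes need no shared entanglement and no side channel. The block length at gap $\eps$ is thus almost quadratic in $1/\eps$, and a quadratic dependence is necessary in general even with unlimited computation. We obtain the same speed of convergence, again in polynomial time, to the Holevo information and to the entanglement-assisted capacity of every quantum channel.

\smallskip
The codes come from a form of polarization with large kernels in which the decoder conditions only on \emph{noisy} parities, and the rate spent on the added noise is recovered later. Consecutive conditional states then stay within a constant factor of each other. We show that this lets a quantum circuit follow the recursion with constant overhead per step, although the states have exponentially large dimension and condition number.
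\end{abstract}

\section{Introduction}

Random codes come within $\eps$ of the capacity of a discrete memoryless channel at block length $O(1/\eps^2)$, but we do not know how to decode them efficiently. Ar{\i}kan's polar codes~\cite{Ari09} led to a constructive version of this statement. For binary inputs, their block length and complexity are polynomial in $1/\eps$~\cite{GX15,HAU14}. Guruswami and Velingker~\cite{GV15}, whose work is our starting point, used an entropy sumset inequality to prove this over all alphabets. Large kernels then brought the block length down to $O(1/\eps^{2+\alpha})$, first for the erasure channel~\cite{FHMV21}, and then for binary symmetric-output channels~\cite{GRY22} and all discrete memoryless channels~\cite{WD21}.

Much less is known for quantum channels. The basic coding theorems achieve the Holevo information for classical messages~\cite{Hol98,SW97}, the coherent information for quantum messages~\cite{Llo97,Dev05}, and the quantum mutual information when entanglement is free~\cite{BSST02}. Their decoders are unstructured measurements, and concatenation leaves a cost exponential in $1/\eps$. Polarization extends to this setting~\cite{WG13,RW14}, and the problem of decoding the resulting codes was taken up in~\cite{WLH13}. Efficient decoders have been found for special families: Pauli and erasure channels~\cite{RDR12,RSDR15}, pure-state and amplitude damping channels~\cite{Ren17,PR22}, and recently pure-loss bosonic channels~\cite{MPPR26}. Message passing for mixed output states~\cite{BMP22} is not known to reach the Holevo information. On the side of block length, Hirche and Reeb~\cite{HR18} proved a weaker analog of the inequality of~\cite{GV15} with quantum side information, and deduced a subexponential bound.

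This paper gives polynomial-time codes with block length $O(1/\eps^{2+\alpha})$ for all three coding theorems and for \emph{all} finite-dimensional quantum channels.

\section{Overview of the Contribution}

Let $\cN$ be a finite-dimensional quantum channel and $\sigma$ an input state. Purify $\sigma$ by a system $R$, and let $B$ be the channel output. The coherent information is $I_c(\sigma,\cN)=H(B)-H(RB)$, and the entanglement-assisted capacity is $C_E(\cN)=\max_\sigma I(R;B)$. The size of a circuit is its number of two-qubit gates. Our main result is the following.

\begin{theorem}\label{thm:quantum}
Fix $\cN$, $\sigma$, $\alpha>0$ and $K\ge1$. For every $N$ there is a code that transmits at least
\[ N\cdot I_c(\sigma,\cN)-O(N^{1/2+\alpha}) \]
qubits in $N$ uses of $\cN$, with error at most $N^{-K}$ in diamond norm and with no other resource. Its encoder and decoder have size $O(N^c)$, where $c$ depends only on $\alpha$ and $K$.
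\end{theorem}

\begin{theorem}\label{thm:classical}
With the same bound on circuit size, and average error probability at most $N^{-K}$, one can transmit in $N$ uses of $\cN$
\begin{enumerate}
\item[(a)] $N\chi-O(N^{1/2+\alpha})$ bits, where $\chi$ is the Holevo information at the output of any fixed finite input ensemble;
\item[(b)] $N\cdot C_E(\cN)-O(N^{1/2+\alpha})$ bits, if the parties share ebits (maximally entangled pairs of qubits).
\end{enumerate}
\end{theorem}

In both theorems, a bounded-error quantum algorithm finds the circuits in time $\mathrm{poly}(N)$, given the entries of the channel and of the input states. A loss of order $\sqrt N$ is unavoidable, for example for qubits sent over a dephasing channel~\cite{TBR16} and for bits sent over a classical-quantum channel of positive dispersion~\cite{TT15}.

Both results rest on a coding theorem for classical-quantum channels in which the encoder is a \emph{permutation} of strings of almost linear length. This form is what allows us to run the code in superposition without losing rate.

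\begin{theorem}\label{thm:cq}
Fix $0<\alpha<\frac12$ and $K\ge 1$. Consider a channel with inputs in $\{0,1\}^s$ and output states of dimension $d$, with Holevo information $\chi$ under the uniform distribution. Let $N\ge s$ be a power of two. Then there is a permutation $\Psi:(f,m)\mapsto(b,e)$ of bit strings, with
\[ |b|=sN,\qquad |m|\ge N\chi-O(sN^{1/2+\alpha}),\qquad |f|+|m|=O(sN^{1+\alpha}), \]
and a decoder with the following property. If $(f,m)$ is uniform and $b$ is sent in $N$ channel uses, then the decoder recovers $m$ from $f$ and the output, except with probability $N^{-K}$. The decoder, $\Psi$ and $\Psi^{-1}$ have circuits of size $(2^sdN)^{O(1)}$, which a bounded-error quantum algorithm finds in that much time. The implied constants depend only on $\alpha$ and $K$.
\end{theorem}

\noindent\textbf{Decoding.} A classical successive cancellation decoder summarizes each sub-block by a likelihood ratio. We have no such summary of a quantum state, so our circuit for a block calls the circuits for its halves as subroutines. The calls are nested to depth $\Theta(\log N)$, and we can afford only a constant overhead at each depth. There are two obstacles.

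First, conditioning on a bit may shrink some eigenvalues of the receiver's state by an arbitrary factor. We therefore condition only on noisy copies of parities. The noise is not wasted, because it is itself decoded later and carries information.

Second, standard circuit tools lose a factor that grows with the precision and with the range of the spectrum. We store the approximate logarithm of the eigenvalue in a register, and only implement an operator on the eigenvalues above a given threshold. Errors are measured in a norm that gives little weight to low thresholds. Each step of the recursion then becomes a series whose later terms need exponentially less precision, and the total overhead is constant.

\smallskip\noindent\textbf{Quantum coding.} We apply Theorem~\ref{thm:cq} once to amplitudes and once to phases. The resulting protocol borrows entanglement and returns most of it. Since the loan is almost linear in the block length, a sequence of blocks that first grows and then shrinks can create the entanglement and use it up, at almost no cost in rate.

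\smallskip\noindent\textbf{Earlier ideas that we use.} The potential argument follows~\cite{GX15,GV15} and its large-kernel versions~\cite{FHMV21,GRY22,WD21}. Recovering added noise is the idea of bits-back coding~\cite{FH97}. Our two recursive rules adapt posterior matching~\cite{SF11} and cascades of parity checks~\cite{Spi96}. The circuit primitives are those of~\cite{GSLW19}. The allocation of precision resembles multilevel Monte Carlo~\cite{Gil08}, and the norm is suggested by Connes' averaging over spectral thresholds~\cite{Con76}. A different way to compose quantum subroutines without logarithmic losses appears in~\cite{BJY24}. The passage to quantum codes builds on~\cite{Dev05,RB08,Har04,DHW04}.

\begin{rmk}
For degradable channels, $\max_\sigma I_c$ is the quantum capacity~\cite{DS05}. In general the unassisted capacities are limits over tensor powers of $\cN$. Our theorems apply to each fixed power, and say nothing about the speed of that limit. Also, the exponent $c$ is very large, and the error is only inverse polynomial. The classical codes of~\cite{WD21} are better in both respects.
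\end{rmk}

Section~\ref{sec:construction} defines the codes of Theorem~\ref{thm:cq}, Section~\ref{sec:polar} bounds their rate, and Section~\ref{sec:decode} builds the decoder. Section~\ref{sec:quantum} derives Theorems~\ref{thm:quantum} and~\ref{thm:classical}. The appendix proves the basic rules for composing circuits.

\section{Construction of the Codes}\label{sec:construction}

\noindent\textbf{Notation.} We write $\lg$ for $\log_2$, $h_2$ for binary entropy, $\|\cdot\|_p$ for Schatten norms and $\|\cdot\|$ for the operator norm. Outside Section~\ref{sec:quantum}, the symbols $\lesssim$ and $\asymp$ hide constants that depend only on $\alpha$ and $K$.

Put $a=\alpha/4$, $\Lambda=0.98^{-a}$ and $K'=4K+8$. We then choose, in this order, a large constant $\ell$ that is a power of two, a small constant $\delta>0$, and an integer $J=\Theta(\lg N)$ with a large implied constant. We may assume that $N$ is large.

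The receiver first replaces each output by the maximally mixed state with probability $1/N$. This lowers $N\chi$ by at most $s+Nh_2(1/N)=O(s+\lg N)$. So we assume that all output states have eigenvalues at least $1/(dN)$.

\subsection{Sources}

A \emph{source} $W=(X;Y,B)$ consists of a random bit string $X$, a classical \emph{history} $Y$ and a quantum system $B$. Put $I(W)=I(X;B\mid Y)$. Let $\rho_{x|y}$ be $\Pr[X=x\mid Y=y]$ times the state of $B$ given $x,y$, and put
\[ A_\nu=A_\nu(y)=\sum_x(-1)^{\nu\cdot x}\rho_{x|y},\qquad \tau=A_0 . \]
Thus $\tau$ is a state and $-\tau\le A_\nu\le\tau$. In a \emph{bit source}, $X$ is a uniform bit independent of $Y$. Its \emph{bias} is $\beta(W)=\E_y\|A_1(y)\|_1$. The best guess of $X$ from $(Y,B)$ errs with probability $(1-\beta(W))/2$.

Let $b_1\cdots b_s$ be a uniform input to one channel use, with output $B$. The \emph{roots} are the bit sources $(b_i;\,b_1\cdots b_{i-1},B)$. Their informations add up to $\chi$. We derive other sources by three operations.
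\begin{itemize}
\item \emph{Pairing} joins two independent copies into $(X_1X_2;\,Y_1Y_2,B_1B_2)$.
\item \emph{Seeding} appends to $Y$ a random \emph{seed}, independent of $(X,B)$ given $Y$.
\item A \emph{look} at a parity $\gamma\cdot X$ draws a bit $V$ with
\[ \Pr[V=v\mid X=x,Y=y]=\tfrac12\Bigl(1+(-1)^v\bigl(\lambda_0+\lambda_1(-1)^{\gamma\cdot x}\bigr)\Bigr). \]
Here $\gamma,\lambda_0,\lambda_1$ are functions of $y$. We require that $|\lambda_0|+|\lambda_1|\le1-2\delta$ and that $V$ is uniform given $Y$. A look produces the bit source $(V;Y,B)$ and the \emph{remainder} $(X;YV,B)$.
\end{itemize}
By the chain rule, a look conserves information:
\begin{equation}\label{eq:chain}
I(X;B\mid Y)=I(V;B\mid Y)+I(X;B\mid YV).
\end{equation}
The operators of the new bit source are $\tau$ and $\lambda_0\tau+\lambda_1A_\gamma$. Those of the remainder are
\begin{equation}\label{eq:update}
A'_\nu=(1+(-1)^v\lambda_0)A_\nu+(-1)^v\lambda_1A_{\nu+\gamma},\qquad\text{and}\qquad 2\delta\,\tau\le\tau'\le2\tau .
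\end{equation}
The \emph{length} $\len(W)$ is the number of channel outputs in $B$.

\subsection{Splitting and Hashing}

There are two rules for processing a bit source. In each, every operation after a look is applied to the remainder. The bit sources produced by the looks are the \emph{children}.

\smallskip\noindent\textbf{Splitting.} Pair $\lg\ell$ times, so that $X\in\{0,1\}^\ell$. Seed with a uniformly random invertible binary matrix $G$, and let $U=GX$. In round $0$, for $i=1,\dots,\ell$, look at $U_i$ through
\[ V_{0,i}=U_i+E_i,\qquad E_i\sim\mathrm{Bernoulli}(\delta). \]
Put $p_{0,i}=\delta$. In round $j=1,\dots,J$, for $i=1,\dots,\ell$, let $p=p_{j-1,i}$ and $\mu=\frac12\min\{p,1-p\}$, and draw $V_{j,i}$ with
\[ \Pr[V_{j,i}=0\mid E_i=1]=\frac12\Bigl(1+\frac{\mu}{p}\Bigr),\qquad \Pr[V_{j,i}=0\mid E_i=0]=\frac12\Bigl(1-\frac{\mu}{1-p}\Bigr). \]
By induction $V_{j,i}$ is uniform given the history, and the new posterior probability of $E_i=1$ is $p_{j,i}=p+(-1)^{V_{j,i}}\mu$. Since $E_i=U_i+V_{0,i}$, this is a look at $U_i$, with $|\lambda_0|+|\lambda_1|\le\frac12$. As $\frac12(\sqrt{3/2}+\sqrt{1/2})<0.97$,
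\begin{equation}\label{eq:match}
\E\sqrt{\min\{p_{j,i},1-p_{j,i}\}}\le0.97^j\sqrt\delta .
\end{equation}

\smallskip\noindent\textbf{Hashing.} Pair $5\lg\ell$ times. Then, as long as the length is below $N$, pair once and make $20$ checks. Finally make $J$ \emph{closing} checks. A \emph{check} seeds with a vector $\gamma$ and draws $V=\gamma\cdot X+\eta$, where $\eta\sim\mathrm{Bernoulli}(1/4)$. The vector $\gamma$ is uniform outside the span of the earlier checks on the current string, including those made on its parts. This makes $V$ uniform given the history.

\smallskip\noindent\textbf{The recursion.} Roots have \emph{age} $0$. A child from round $j$ of a split is older than its parent by $j$, and a child of a hash has the age of its parent. A bit source is \emph{frozen} if
\[ \len>N/(\ell^5J),\qquad\text{or}\qquad\Lambda^{\age}>N,\qquad\text{or it comes from a closing check.} \]
Otherwise it is \emph{active}. Some bit sources are \emph{marked}, in any way such that
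\begin{equation}\label{eq:mark}
\beta(W)\ge1-\ell^{-23}\ \Longrightarrow\ W\text{ is marked}\ \Longrightarrow\ \beta(W)\ge1-\ell^{-11}.
\end{equation}
Starting from the roots, we hash each marked active source and split each unmarked active source. Every source that occurs is derived from a root by $O(\lg N)$ operations.

In the \emph{ideal experiment} we run this recursion on $N$ channel uses with uniform inputs, with fresh seeds and noise for each copy. A source $W$ then has $N/\len(W)$ independent copies.

\begin{lemma}\label{lem:count}
The active sources have at most $2sN^{1+2a}$ copies in total.
\end{lemma}
\begin{proof}
Give a bit source the score $\len^{-1-a}\Lambda^{-a\cdot\age}$, and ignore closing checks. The total score of the children, divided by that of the parent, is at most $\ell^{-a}\sum_{j\ge0}\Lambda^{-aj}$ for a split and $20\ell^{-5}$ for a hash. Both are at most $\frac12$, so all scores add up to at most $2s$. An active source has score at least $N^{-2a}/\len$.
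\end{proof}

\subsection{Encoding Map}\label{sec:enc}

In the ideal experiment, let $b$ be the channel input, let $e'$ list the bits $V_{j,i}$ with $j\ge1$ of all splits, and let $\eta$ list the noise bits of all checks. These three strings and the seeds are independent, and $b,e'$ are uniform. By \eqref{eq:match} and Lemma~\ref{lem:count}, except with probability $N^{-K'}$, every split satisfies
\begin{equation}\label{eq:round}
E_i=1\iff p_{J,i}>\tfrac12 .
\end{equation}

For the actual code we take \eqref{eq:round} as the definition of $E_i$. Fix the seeds and $\eta$. A split then maps its $\ell$ bits, together with $\ell J$ bits of $e'$, bijectively to the bits of its children. A hash with check matrix $H$, which has full row rank, maps its string $X$ bijectively to the bits $HX+\eta$ of its children and the non-pivot coordinates of $X$. Composing these maps gives a bijection $(b,e')\mapsto(f,r)$, efficient in both directions. Here $f$ lists the frozen bits and $r$ lists the non-pivot coordinates.

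It remains to turn $\eta$ into uniform bits. Let $n=|\eta|$, and draw $w\sim\mathrm{Binomial}(n,1/4)$. By Hoeffding's inequality there is an integer
\begin{equation}\label{eq:shape}
t\ge n\,h_2(1/4)-O\bigl(\sqrt{n\lg N}+\lg N\bigr)
\end{equation}
such that $\binom nw\ge2^tN^{K'}$ except with probability $N^{-K'}$. If $t<0$, replace it by $0$. Draw a uniform integer $0\le w'<\lfloor\binom nw/2^t\rfloor$, and count $(w,w')$ among the seeds. (If this range is empty, the construction fails.) For $m_0\in\{0,1\}^t$, let $\eta$ be the string of weight $w$ with lexicographic rank $2^tw'+m_0$. When $m_0$ is uniform, $\eta$ is within total variation distance $2N^{-K'}$ of its ideal law.

Finally put $m=(r,m_0)$ and $e=(e',m_0)$, and let $\Psi$ be the resulting permutation $(f,m)\mapsto(b,e)$. With random seeds and uniform $(f,m)$, the joint law of all variables is within $3N^{-K'}$ of the ideal experiment. Lemma~\ref{lem:count} gives $|b|+|e|\lesssim sJN^{1+2a}\lesssim sN^{1+\alpha}$.

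\subsection{Bhattacharyya Parameter}

For any source, define
\[ Z(W)=\E_y\sum_{x\ne x'}\bigl\|\sqrt{\rho_{x|y}}\sqrt{\rho_{x'|y}}\bigr\|_1 . \]
For bit sources, $1-Z\le\beta\le\sqrt{1-Z^2}$ by~\cite{FvdG99}, and $I\le\sqrt{1-Z^2}$ by~\cite[Proposition~1]{WG13}. Hence
\begin{equation}\label{eq:IZ}
I(W)\le\sqrt{2\beta(W)},\qquad Z(W)\le\sqrt{2(1-\beta(W))}.
\end{equation}

\begin{lemma}\label{lem:hash}
The last remainder of a hash satisfies $\E_y\bigl[1-\|A_\nu(y)\|_1\bigr]\le0.94^J$ for every $\nu$.
\end{lemma}
\begin{proof}
Pairing squares $1+Z$. A check multiplies the term of $(x,x')$ by $\sqrt3/2$ if $\gamma\cdot(x+x')=1$, and by $1$ otherwise. The final string has at least $\ell^5J$ bits, so the number of checks never exceeds a fraction $21\ell^{-5}$ of the current string length. The first case therefore has probability at least $0.45$, and a check multiplies $Z$ by at most $0.55+0.45\sqrt3/2<0.94$.

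By \eqref{eq:mark} and \eqref{eq:IZ} we start with $Z\le2\ell^{-11/2}$, so $Z\le1$ after the initial pairings. This bound is restored after each further pairing, since $3\cdot0.94^{20}<1$. The closing checks give $Z\le0.94^J$.

Let $\rho_c$ be the sum of $\rho_{x|y}$ over $x$ with $\nu\cdot x=c$. The Powers--St{\o}rmer inequality gives $1-\|\rho_0-\rho_1\|_1\le2\|\sqrt{\rho_0}\sqrt{\rho_1}\|_1$. The last norm equals the trace norm of the block matrix $(\sqrt{\rho_{x|y}}\sqrt{\rho_{x'|y}})$, indexed by $\nu\cdot x=0$ and $\nu\cdot x'=1$. This is at most the sum of the norms of the blocks, so the expectation in the lemma is at most $Z$.
\end{proof}

\section{Quantification of Polarization}\label{sec:polar}

We now show that little information ends up in frozen sources. We use the following bound, whose constant does not depend on the dimension of $B$. It combines the quantum asymptotic equipartition property~\cite[Theorem~9]{TCR09} with the direct parts of data compression and privacy amplification by two-universal hashing~\cite[Theorems~1 and~3]{RR12}.

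\begin{fact}\label{fact:aep}
There is an absolute constant $C$ such that the following holds. Let $X$ be a bit with quantum side information $B$, let $2^{-\ell/C}\le\xi\le\frac12$, and let $\phi:\{0,1\}^\ell\to\{0,1\}^i$ be drawn from a two-universal family. If $i\le\ell H(X|B)-C\sqrt{\ell\lg(1/\xi)}$, then $\phi(X^\ell)$ is within trace distance $\xi$ of being uniform and independent of $(\phi,B^\ell)$. If $i\ge\ell H(X|B)+C\sqrt{\ell\lg(1/\xi)}$, then $X^\ell$ can be recovered from $(\phi,\phi(X^\ell),B^\ell)$ with error at most $\xi$.
\end{fact}

\subsection{Decay of the Potential}

For a bit source $W$, put $\Phi(W)=\ell^{-2}$ if $W$ is marked, and $\Phi(W)=\beta(W)^a$ otherwise. By \eqref{eq:mark} and \eqref{eq:IZ}, we always have $\Phi\le\beta^a$ and $I\le\ell^2\Phi$. The \emph{potential} of $W$ is
\[ \pi(W)=\len(W)^{-1/2-3a}\,\Lambda^{\age(W)}\,\Phi(W). \]

\begin{lemma}\label{lem:potential}
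The children of an active source $W$, other than closing checks, have total potential at most $\pi(W)/2$.
\end{lemma}

\noindent\textbf{Overview of proof.} A hash has very few children per input bit. In a split, the rounds $j\ge1$ carry little information because $\delta$ is small, and round $0$ behaves like a noiseless random kernel. We analyze that kernel by a Fourier expansion if the bias is small, and by Fact~\ref{fact:aep} otherwise.

\begin{proof}
For a hash, it suffices to note that $20\sum_{t\ge1}(\ell^52^t)^{-1/2}\le\ell^{-2}/2$.

For a split, let $\beta=\beta(W)$, and let $W_{j,i}$ be the child belonging to $V_{j,i}$. We must show that
\begin{equation}\label{eq:goal}
\sum_{j,i}\Lambda^j\,\Phi(W_{j,i})\le\tfrac12\,\ell^{1/2+3a}\beta^a .
\end{equation}
Let $\sigma_0,\sigma_1$ be the states of $(Y,B)$ in $W$ given $X=0,1$, and put $\sigma_x=\sigma_{x_1}\otimes\dots\otimes\sigma_{x_\ell}$. Then $\|\sigma_x-\sigma_{x'}\|_1\le2\ell\beta$ for all $x,x'$. If $Y'$ consists of $G$ and the earlier looks of this split, then
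\[ \beta(W_{j,i})=\E_{Y'}\bigl\|\E[(-1)^{V_{j,i}}\sigma_X\mid Y']\bigr\|_1 . \]

For $j\ge1$, the two values of $V_{j,i}$ give conditional laws of $X$ at total variation distance $\min\{p_{j-1,i},1-p_{j-1,i}\}$. So \eqref{eq:match} gives $\beta(W_{j,i})\le\ell\beta\cdot0.97^{j-1}\sqrt\delta$. Since $\Lambda\cdot0.97^a<1$, these rounds contribute at most $\beta^a$ to \eqref{eq:goal} when $\delta$ is small enough.

For round $0$, let $\beta_i^*$ be the bias that $W_{0,i}$ would have without noise, and put $\xi=\ell^{-24/a}$. The strings $G^{-1}(V_0+E)$ and $G^{-1}V_0$ differ with probability at most $\ell\delta$. For small $\delta$ it follows that
\[ |\beta(W_{0,i})-\beta_i^*|\le2\ell^2\delta\beta\le\xi\beta . \]

\noindent\underline{Case 1}: $\beta\le1/\ell$. Expand $\sigma_x=\sum_\nu(-1)^{\nu\cdot x}\hat\sigma_\nu$. Then $\|\hat\sigma_\nu\|_1=\beta^{\mathrm{wt}(\nu)}$. A vector $\nu$ contributes to $\beta_i^*$ only if it is the $i$th row of $G$ plus a combination of earlier rows. Each of these $2^{i-1}$ vectors is a uniformly random nonzero vector, so
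\[ \beta_i^*\le\frac{2^{i-1}}{2^\ell-1}\bigl((1+\beta)^\ell-1\bigr)\le2^{i-\ell}\cdot2\ell\beta . \]
Thus round $0$ contributes at most $\sum_i(\beta_i^*)^a+\ell(\xi\beta)^a=O_a(\ell^a)\,\beta^a$.

\noindent\underline{Case 2}: $\beta>1/\ell$. The first $i$ rows of $G$ form a two-universal hash function. By Fact~\ref{fact:aep}, all but $O_a(\sqrt{\ell\lg\ell})$ indices have $\beta_i^*\le2\xi$ or $\beta_i^*\ge1-2\xi$. In the first event $\Phi(W_{0,i})\le(3\xi)^a\le\ell^{-2}$, and in the second $W_{0,i}$ is marked. So round $0$ contributes $O_a(\sqrt{\ell\lg\ell})\le O_a(\ell^{1/2+2a})\,\beta^a$.

In both cases \eqref{eq:goal} holds when $\ell$ is large in terms of $a$.
\end{proof}

\subsection{The Rate}

\begin{lemma}\label{lem:rate}
$|m|\ge N\chi-O(sN^{1/2+\alpha})$.
\end{lemma}
\begin{proof}
By \eqref{eq:chain}, $N\chi$ is the sum of $N\cdot I(W)/\len(W)$ over the frozen sources and the last remainders of all splits and hashes. By Lemma~\ref{lem:potential}, the bit sources other than closing checks have total potential at most $2s$.

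If $W$ is frozen because of its length or age, then
\[ \frac{N\cdot I(W)}{\len(W)}\le\ell^2N\,\pi(W)\len(W)^{-1/2+3a}\Lambda^{-\age(W)}\lesssim JN^{1/2+3a}\,\pi(W). \]
A hashed source has potential at least $\ell^{-2}N^{-1/2-3a}$, so there are $O(sN^{1/2+3a})$ of them. Each has $J$ closing checks, which have length $N$ and contribute at most $1$ each. Hence all frozen sources together contribute $O(sJN^{1/2+3a})$.

The last remainder of a split has information at most $\sum_i\E\,h_2(p_{J,i})\le2\ell\cdot0.97^J$, by \eqref{eq:match}. By Lemma~\ref{lem:count} these remainders contribute $O(1)$.

The last remainders of the hashes contribute at most their total entropy given the histories, which is $|r|+|\eta|\,h_2(1/4)$. The lemma now follows from \eqref{eq:shape} and $|\eta|\le2sN^{1+2a}$.
\end{proof}

\section{Efficient Decoding}\label{sec:decode}

This section shows that a parity which is almost determined by $B$ can be measured efficiently.

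\begin{theorem}\label{thm:measure}
For every source in the construction and every $0<\xi<1$, there is a circuit of size $(2^sdN/\xi)^{O(1)}$, constructible in that much time, that receives $y$, $\nu$ and $B$ and guesses $\nu\cdot X$. Given $Y=y$, it errs with probability at most
\[ C_0\sqrt{1-\|A_\nu(y)\|_1}+\xi , \]
where $C_0$ is an absolute constant.
\end{theorem}

By \eqref{eq:update}, all eigenvalues of all the states $\tau$ are at least $2^{-L+2}$, for some $L=O(N\lg(dN))$. Below, $y$ and $\nu$ are read-only classical inputs, and every bound holds for each of their values.

\subsection{Frames and Prices}

A \emph{graded space} is a register whose basis states have a \emph{level} $i\in[-L,L]$, together with a subspace $\cS$, its \emph{support}. The level is the content of a subregister, or the sum of two. The support is invariant under the projectors $Q_i$ onto the levels, and is used only in the analysis. Put
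\[ P_m=\sum_{i\ge m}Q_i,\qquad D=\sum_i2^iQ_i . \]
The \emph{weight} of the space is $\sum_i2^i\dim Q_i\cS$.

Fix a smooth $g:(0,\infty)\to[0,1]$ that vanishes outside $(\frac12,2)$ and satisfies $\sum_{i\in\mathbb Z}g(t/2^i)^2=1$. A \emph{frame} for a state $\tau$ is an isometry
\[ F=\sum_i\ket i\otimes\iota\,g(\tau/2^i), \]
where $\iota$ is any isometry into a register. The level is $i$, and the support is $\bigoplus_i\ket i\otimes\mathrm{range}\bigl(\iota\,g(\tau/2^i)\bigr)$. An eigenvalue $t$ of $\tau$ appears only at levels with $t/2<2^i<2t$. Therefore the weight is at most $3$, the projector $\Pi=FF^\dagger$ changes the level by at most $1$, and
\begin{equation}\label{eq:frame}
\tau/2\le F^\dagger DF\le2\tau,\qquad F\tau F^\dagger\le2D .
\end{equation}
(The last inequality is equivalent to $F^\dagger D^{-1}F\le2\tau^{-1}$.) In a tensor product of two frames we add the levels. The same statements then hold with weight $9$, level change $2$, and the constant $4$ in \eqref{eq:frame}. For an operator $A$ on $B$, put
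\[ A^\flat=D^{-1/2}FAF^\dagger D^{-1/2},\qquad A^\sharp=F\tau^{-1/2}A\tau^{-1/2}F^\dagger . \]
Both have bounded norm when $\pm A\lesssim\tau$, and both respect tensor products. Also $\tau^\sharp=\Pi$.

A \emph{family} $O=(O_m)_{|m|\le L}$ consists of operators from one support to another. Define
\[ \|O\|_*=\Bigl(\sum_m2^m\|O_m\|_4^4\Bigr)^{1/4}. \]
A unitary circuit \emph{block-encodes} the contraction obtained by starting its ancillas in $\ket0$ and projecting them onto $\ket0$ at the end. An \emph{encoding of $O$ with error $\eps$} is a circuit that reads $m$ and block-encodes some $\tilde O_m$, where $\tilde O-O$ and $\tilde O^\dagger-O^\dagger$, restricted to the supports, have $\|\cdot\|_*\le\eps$. Nothing is required outside the supports.

We measure circuits in \emph{units} of $(2^sdN)^{O(1)}$ gates, rounding up. One unit suffices for arithmetic on levels and histories, and for any rotation whose angle depends on $O(1)$ levels and $O(\lg N)$ bits of history. This covers the coefficients $\lambda_0,\lambda_1$ of our looks. The empty circuit encodes zero. We write $\cost(O)\le c$ if, for every $\eps>0$, there is an encoding with error $\eps$ and at most $c/\eps$ units.

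All families below satisfy $\|O_m\|\le M$ for a constant $M$. Their \emph{price} is $p(O)=\cost(\theta O/M)$, where $\theta$ is a small absolute constant. A family is \emph{explicit} if it multiplies by a given function of $m$, the levels and $O(\lg N)$ bits of history, or if it appends a register holding $m+j$ for a fixed $j$. The next lemma is proved in Appendix~\ref{app:rules}.

\begin{lemma}\label{lem:rules}
Replacing $M$ by another constant bound changes the price by at most a constant factor. Moreover:
\begin{enumerate}
\item[(a)] The prices of $O^\dagger$, $O+O'$ and $OO'$ are $\lesssim p(O)+p(O')$. If $R$ is explicit and $\|R_m\|\le r\lesssim1$, then $p(RO)\lesssim r\,p(O)$.
\item[(b)] For every integer $j$, the family $(O_{m+j})_m$ has price $\lesssim2^{-j/4}p(O)$.
\item[(c)] If $O$ is Hermitian and $\phi$ is a fixed smooth function with $\phi(0)=0$, then $p(\phi(O))\lesssim p(O)$.
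\item[(d)] Let $O=\sum_{j\ge0}O^{(j)}$ be a finite sum, where $O$ and all $O^{(j)}$ are bounded by $M$. If $p(O^{(j)})\le2^{-j/4}c$ for all $j$, then $p(O)\lesssim c$.
\end{enumerate}
\end{lemma}

For a single bounded Hermitian operator $T$ on $\cS$, let $p[T]$ be the price of the family of its \emph{corners} $(P_mTP_m)_m$. We may use corners with any integer index. Those above $L$ vanish. Those below $-L$ equal the corner at $-L$, and including them at most doubles $\|\cdot\|_*^4$. Since
\[ P_mTP_m=\sum_{j\ge0}\bigl(P_{m+j}TQ_{m+j}+Q_{m+j}TP_{m+j+1}\bigr), \]
parts (a), (b) and (d) give
\begin{equation}\label{eq:column}
p[T]\lesssim p\bigl((P_mTQ_m)_m\bigr).
\end{equation}
Also, $\|(P_m)_m\|_*^4$ is at most twice the weight. So on a space of bounded weight, $p[T]\lesssim1$ whenever the corners of $T$ have an exact encoding in one unit. This applies to $T=1$.

\subsection{Tensor Products}

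\begin{lemma}\label{lem:tensor}
If $T_1,T_2$ are bounded Hermitian operators on graded spaces of weight at most $3$, then $p[T_1\otimes T_2]\lesssim p[T_1]+p[T_2]$.
\end{lemma}

\noindent\textbf{Overview of proof.} By \eqref{eq:column} we only need transitions that do not lower the total level. At least one factor does not go down, and if we apply that factor first, we never leave the corner. This counts twice the transitions in which both factors go up. Those are cheap, because a long jump in one factor confines it to a small subspace, which suppresses the error made in the other factor.

\begin{proof}
Let $c=p[T_1]+p[T_2]$. We have $P_m(T_1\otimes1)P_m=\sum_iP_{m-i}T_1P_{m-i}\otimes Q_i$. To encode it, read the level $i$ of the second factor and call the corner $m-i$ of $T_1$. This multiplies the fourth power of the error by at most $2\sum_i2^i\dim Q_i\cS_2\le6$. Hence $p[T_1\otimes1]\lesssim c$, and likewise $p[1\otimes T_2]\lesssim c$.

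Write a block of $T_1\otimes T_2$ as going from levels $(i,i')$ to levels $(i+j_1,i'+j_2)$. If $j_1+j_2\ge0$, then $j_1\ge0$ or $j_2\ge0$. So
\begin{equation}\label{eq:incl}
P_m(T_1\otimes T_2)Q_m=P_m(1\otimes T_2)P_m(T_1\otimes1)Q_m+P_m(T_1\otimes1)P_m(1\otimes T_2)Q_m-\sum_{j\ge0}R_m^{(j)},
\end{equation}
where $R^{(j)}_m$ collects the blocks with $i+i'=m$ and $\min\{j_1,j_2\}=j$. The first two terms have price $\lesssim c$. By \eqref{eq:incl} itself, the sum over $j$ has bounded norm.

The part of $R_m^{(j)}$ with $j_1=j\le j_2$ is
\[ \sum_{i+i'=m}U_i\otimes U'_{i'},\qquad\text{where }U_i=Q_{i+j}T_1Q_i,\quad U'_{i}=P_{i+j}T_2Q_{i}. \]
The summands have orthogonal domains and orthogonal ranges. So the sum is bounded, and its $\|\cdot\|_*$-norm is $\|U\|_*\|U'\|_*$. Bounding ranks by the dimensions of the ranges gives
\[ \|U\|_*^4,\ \|U'\|_*^4\lesssim\max_{k=1,2}\sum_i2^i\dim P_{i+j}\cS_k\lesssim2^{-j}. \]
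To encode the sum, copy the level $i$ to a scratch register. Call the corners $i$ and $m-i$ with error $\eps'$, between the stated level projectors. Then erase the scratch register using the new level $i+j$. The same product formula, applied to the three error terms, shows that the error is $\lesssim2^{-j/4}\eps'+\eps'^2$. The adjoint obeys the same bound.

Suppose the target error is $\eps$. If $\eps\ge\|U\|_*\|U'\|_*$, use the empty circuit. Otherwise $\eps\lesssim2^{-j/2}$, and we can take $\eps'\asymp2^{j/4}\eps$. So the price is $\lesssim2^{-j/4}c$. The part with $j_2=j<j_1$ is handled in the same way. Lemma~\ref{lem:rules}(d) and \eqref{eq:column} finish the proof.
\end{proof}

\subsection{Changing the Frame}

\begin{lemma}\label{lem:reframe}
Let $F$ be a frame, or a tensor product of two frames, for $\tau$. Let $S$ be a state with $2\delta\tau\le S\le2\tau$, and let $-S\le A\le S$. Suppose that $p[\Pi]$, $p[S^\flat]$ and $p[A^\flat]$ are at most $c$, where $c\ge1$. Define a frame for $S$ by
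\[ F'=\sum_i\ket i\otimes F\,g(S/2^i). \]
\begin{enumerate}
\item[(a)] With respect to $F'$, we have $p[A^\flat]\lesssim c$ and $p[A^\sharp]\lesssim c$.
\item[(b)] For $0<\xi<\frac12$, a circuit of $c\,\xi^{-O(1)}$ units maps $F\sqrt S$ to within $\xi$ of $F'\sqrt S$ in the norm $\|\cdot\|_2$. Here ancillas start and end in $\ket0$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Overview of proof.} The explicit operator $D$ is within a constant factor of $S$, so it serves as a preconditioner. With it, each resolvent of $S$ is the inverse of a well-conditioned operator. The new frame is made of smooth functions of these resolvents.

\begin{proof}
Until the end of Step 3, all notation refers to the old frame, and all operators act on $\cS$.

\smallskip\noindent\underline{Step 1}: \emph{Extending $S$ to the support.} Let $\Pi^\perp=1-\Pi$, and put
\[ \hat S=FSF^\dagger+\Pi^\perp D\Pi^\perp,\qquad \tilde S=D^{-1/2}\hat SD^{-1/2}. \]
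By \eqref{eq:frame}, $FSF^\dagger\asymp\Pi D\Pi$. Since $\Pi$ changes levels by at most $2$, the operator $D^{1/2}\Pi D^{-1/2}$ is bounded, and so $\Pi D\Pi+\Pi^\perp D\Pi^\perp\lesssim D$. This sum is also at least $D/2$. Hence $\hat S\asymp D$ and $\tilde S\asymp1$.

The operator $P_mD^{-1/2}\Pi^\perp D\Pi^\perp D^{-1/2}Q_m$ is a combination, with bounded coefficients, of boundedly many products of blocks of $P_{m-4}\Pi^\perp P_{m-4}$. By \eqref{eq:column} it follows that $p[\tilde S]\lesssim c$.

\smallskip\noindent\underline{Step 2}: \emph{Functions of $\hat S$.} Define the explicit families
\[ \sa_m=\Bigl(\frac{2^m}{D+2^m}\Bigr)^{1/2},\qquad\sbb_m=\Bigl(\frac{D}{D+2^m}\Bigr)^{1/2}. \]
For every bounded Hermitian $T$ we claim that
\begin{equation}\label{eq:soft}
p\bigl((\sbb_mT\sbb_m)_m\bigr)\lesssim p[T].
\end{equation}
Indeed, $T=P_mTP_m+\sum_{j\ge1}(Q_{m-j}TP_{m-j}+P_{m-j+1}TQ_{m-j})$, and $\|\sbb_mQ_{m-j}\|\le2^{-j/2}$. After multiplying by $\sbb_m$ on both sides, the $j$th term has price $\lesssim2^{-j/2}2^{j/4}p[T]$. So Lemma~\ref{lem:rules}(d) applies.

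Let $M_m=\sa_m^2+\sbb_m\tilde S\sbb_m=1+\sbb_m(\tilde S-1)\sbb_m$. Then $M_m\asymp1$. By \eqref{eq:soft} and Lemma~\ref{lem:rules}(c), the family $M_m^{-1}-1$ has price $\lesssim c$. We have
\begin{equation}\label{eq:resolvent}
2^m(\hat S+2^m)^{-1}=\sa_mM_m^{-1}\sa_m,\qquad\hat S(\hat S+2^m)^{-1}=\sbb_m^2-\sa_m(M_m^{-1}-1)\sa_m .
\end{equation}
The second family thus has price $\lesssim c$. If $h$ is a fixed smooth function vanishing outside $(\frac12,2)$, then $h(\hat S/2^m)$ is a smooth function of that family, with value $0$ at $0$. So $h(\hat S/2^m)$ has price $\lesssim c$ too.

\smallskip\noindent\underline{Step 3}: \emph{The new corners.} Put $h_1(t)=(1+t)h(t)$. By \eqref{eq:resolvent}, the family
\[ \Theta_m=\sa_m^{-1}h(\hat S/2^m)=M_m^{-1}\sa_m\,h_1(\hat S/2^m) \]
is bounded and has price $\lesssim c$. Define operators from $\mathbb C^{2L+1}\otimes\cS$ to $\cS$ by
\[ \Gamma_m=(D+2^m)^{1/2}\sum_{i\ge m}2^{-i/2}h(\hat S/2^i)\bra i=\sum_{j\ge0}\Bigl(\frac{D+2^m}{D+2^{m+j}}\Bigr)^{1/2}\Theta_{m+j}\bra{m+j}. \]
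For $t>0$ we have $\sum_{i\ge m}2^{-i}h(t/2^i)^2\lesssim(t+2^m)^{-1}$. Hence $\Gamma_m\Gamma_m^\dagger\lesssim M_m^{-1}\lesssim1$. Parts (a), (b) and (d) of Lemma~\ref{lem:rules} give $p(\Gamma)\lesssim c$.

By \eqref{eq:soft}, the family $\Gamma_m^\dagger(\sbb_mA^\flat\sbb_m)\Gamma_m$ has price $\lesssim c$. Since $\hat SF=FS$, its block at new levels $i,i'\ge m$ is
\[ 2^{-(i+i')/2}\,F\,h(S/2^i)\,A\,h(S/2^{i'})\,F^\dagger . \]
For $h=g$ this is the corner of $A^\flat$ in the new frame. For $h(t)=g(t)/\sqrt t$ it is the corner of $A^\sharp$. These corners preserve the new support, and restricting to it can only decrease errors. This proves (a).

\smallskip\noindent\underline{Step 4}: \emph{Applying the new frame.} We first relate $\|\cdot\|_*$ to errors on a state. Let $\psi$ have range in a support of weight at most $9$, with $\psi\psi^\dagger\le CD$. For any family $\Delta$ on that support, H\"older's inequality and Cauchy--Schwarz give
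\begin{equation}\label{eq:state}
\sum_m\|\Delta_mQ_{m+j}\psi\|_2^2\le C\sum_m2^{m+j}\|\Delta_m\|_4^2\sqrt{\dim Q_{m+j}\cS}\le3C\,2^{j/2}\|\Delta\|_*^2 .
\end{equation}

Let $\psi=F\sqrt S$, $\psi'=F'\sqrt S$ and $\Upsilon=\sum_m\ket m\otimes g(\hat S/2^m)$. Then $\Upsilon\psi=\psi'$ and $\Upsilon^\dagger\psi'=\psi$. Write $\Upsilon=\sum_j\Upsilon_j$, where $\Upsilon_j=\sum_m\ket m\otimes g(\hat S/2^m)Q_{m+j}$. Both $\hat S^{1/2}D^{-1/2}$ and $\hat S^{-1/2}D^{1/2}$ are bounded, so $\|\Upsilon_j\|\lesssim2^{-|j|/2}$.

We block-encode $\theta\Upsilon_j$ approximately, by computing $m$ from the old level and calling an encoding of $\theta g(\hat S/2^m)$ with error $2^{-\Omega}$. Average these circuits over $|j|\le\Omega$, and scale down so that the overall factor is $\kappa=\sin(\pi/2k)$, with $k=O(\Omega)$ odd. Apply \eqref{eq:state} to $\psi$, and with $j=0$ to $\psi'$. The block-encoded contraction $Z$ satisfies
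\[ \|Z\psi-\kappa\psi'\|_2+\|Z^\dagger\psi'-\kappa\psi\|_2\lesssim2^{-\Omega/2}. \]
So $(\psi',\pm\psi)$ are approximate eigenvectors of $\left(\begin{smallmatrix}0&Z\\Z^\dagger&0\end{smallmatrix}\right)$, with eigenvalues $\pm\kappa$. We block-encode the Chebyshev polynomial $T_k$ of this matrix with $O(k)$ calls (see Appendix~\ref{app:rules}). As $T_k$ is odd, $|T_k(\kappa)|=1$ and $|T_k'|\le k^2$, the result maps $\psi$ to $\psi'$, up to a known sign, with error $O(k^22^{-\Omega/2})$. Since $\|\psi'\|_2=1$, the error of the whole unitary circuit is at most a constant times the square root of this. Taking $\Omega=O(\lg(1/\xi))$ proves (b).
\end{proof}

\subsection{The Measurement}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
We assign frames to sources along their derivation, and bound $p[A_\nu^\flat]$ and $p[A_\nu^\sharp]$ for all $\nu$. This includes $p[\Pi]=p[A_0^\sharp]$. For a root, the graded space has dimension $O(Ld)$ and there are at most $2^s$ histories. So the corners and the frame itself can be implemented exactly in one unit.

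For a pairing, apply Lemma~\ref{lem:tensor}, and then Lemma~\ref{lem:reframe} with $S=\tau_1\otimes\tau_2$. For a look, the new operators are combinations of two old ones, and \eqref{eq:update} lets us apply Lemma~\ref{lem:reframe}. Seeding changes nothing. Each of the $O(\lg N)$ operations multiplies the prices by a constant, so the final prices are $N^{O(1)}$.

Composing the circuits of Lemma~\ref{lem:reframe}(b) implements the final frame $F$ on $\sqrt\tau$. Errors add under pairing, and grow by at most $\sqrt2$ under a look because $\tau'\le2\tau$. So any inverse polynomial accuracy takes polynomial size. These circuits are run one after another, and are never called by the encodings.

Now let $A=A_\nu=\rho_0-\rho_1$ and $\tau=\rho_0+\rho_1$, as in Lemma~\ref{lem:hash}. Put $\zeta=1-\|A\|_1$ and $T=\tau^{-1/2}A\tau^{-1/2}$. In the rest of this proof all constants are absolute. H\"older's inequality gives
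\[ \tr TA=\|\tau^{-1/4}A\tau^{-1/4}\|_2^2\ge\|A\|_1^2\ge1-2\zeta . \]
Since $\|T\|\le1$, it follows that
\begin{align*}
\sum_{c=0,1}\bigl\|(T-(-1)^c)\sqrt{\rho_c}\bigr\|_2^2&=\tr\tau T^2-2\tr TA+1\le4\zeta,\\
\bigl\|T\sqrt\tau-\sqrt\tau\,T\bigr\|_2^2&=2\tr\tau T^2-2\tr TA\le4\zeta .
\end{align*}
Let $T_{\rm far}$ be the part of $A^\sharp=FTF^\dagger$ that changes the level by at least $3$. It connects only eigenvalues $t_u,t_v$ of $\tau$ that differ by a factor of at least $2$. By \eqref{eq:frame},
\[ \|T_{\rm far}F\sqrt\tau\|_2^2\le2\|T_{\rm far}D^{1/2}\|_2^2\le4\sum_{t_u/t_v\notin(1/2,2)}t_v|T_{uv}|^2=O\Bigl(\sum_{u,v}(\sqrt{t_u}-\sqrt{t_v})^2|T_{uv}|^2\Bigr)=O(\zeta). \]

The rest of $A^\sharp$ consists of five block diagonals. To encode one, compute the lower of its two levels from the input level, call that corner with error $\eps$, and erase the index using the output level. Average the five circuits, take the Hermitian part, and scale so that the overall factor is $\kappa=\sin(\pi/2k)$, for an absolute odd constant $k$. By \eqref{eq:state}, the resulting Hermitian contraction $Z$ satisfies
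\[ \sum_{c=0,1}\bigl\|(Z-(-1)^c\kappa)F\sqrt{\rho_c}\bigr\|_2^2=O(\zeta+\eps^2). \]
Up to a known sign, $T_k(Z)$ satisfies the same bound with $1$ in place of $\kappa$. A Hadamard test on its block-encoding thus returns $\nu\cdot X$ with error $O(\sqrt\zeta+\eps)$.

Every circuit above is specified by the numerical bounds on the prices and by the circuits for the roots. It can therefore be written down in time polynomial in its size.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cq}}

The decoder recovers the roots in order, by the following recursive procedure. The procedure is given the histories of all copies of a bit source, and returns their bits.
\begin{itemize}
\item For a frozen source, read the bits from $f$.
\item For a split, recover the children in order. Then compute $E$ by \eqref{eq:round}, and $X=G^{-1}(V_0+E)$.
\item For a hash, recover the children in order. Then measure each coordinate of the last remainder by Theorem~\ref{thm:measure}. To do so, run the circuit unitarily, copy its answer, and run it backwards.
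\end{itemize}
The history of a child consists of histories of its parent, seeds and earlier children, so it is known when needed. At the end the decoder knows $r$ and $\eta$, and hence $m$.

By Lemma~\ref{lem:hash} and Jensen's inequality, we can choose $J$ and $\xi$ so that each measurement errs with probability at most $N^{-K'}$ in the ideal experiment. If all classical variables are purified, it then differs from writing down the correct answer by at most $\sqrt{2N^{-K'}}$ in norm. There are at most $N^3$ measurements, by Lemma~\ref{lem:count}. The triangle inequality and Section~\ref{sec:enc} bound the error probability, averaged over the seeds, by $N^{-2K}$. By Markov's inequality, random seeds give error at most $N^{-K}$, except with probability $N^{-K}$. The lengths were bounded in Section~\ref{sec:enc} and Lemma~\ref{lem:rate}.

It remains to find marks for the active sources that satisfy \eqref{eq:mark}. The marks of frozen sources matter only in the analysis. Run the circuit of Theorem~\ref{thm:measure} with $\xi=\ell^{-11}/8$ on simulated samples of the source. If $\beta\ge1-\ell^{-23}$, its error is at most $2\xi$, because $C_0$ is absolute and $\ell$ is large. If $\beta<1-\ell^{-11}$, every measurement has error above $4\xi$. So $O(\lg N)$ samples per source distinguish these cases with negligible failure probability. \qed

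\section{Extension to Arbitrary Quantum Channels}\label{sec:quantum}

In this section implied constants may also depend on the channel and its input states. We decrease $\alpha$ and increase $K$ as needed.

\begin{proof}[Proof of Theorem~\ref{thm:classical}(a)]
Let $N$ be a power of two. Round the probabilities of the ensemble to multiples of $2^{-s}$, where $s=\lg N+O(1)$. By continuity of entropy, this changes $\chi$ by $O(\lg N/N)$. The input is now a function of $s$ uniform bits. Apply Theorem~\ref{thm:cq}, and fix $f$ at random. For general $N$, use one block for each power of two above $\sqrt N$ in the binary expansion of $N$.
\end{proof}

A \emph{coherent bit}~\cite{Har04} is the isometry $\ket u\mapsto\ket u\ket u$, for $u\in\{0,1\}$, where the sender keeps the first copy and the receiver gets the second.

\begin{lemma}\label{lem:father}
Let $n$ be a power of two and $\Delta=n^{1/2+\alpha}$. There is a one-way protocol of size $\mathrm{poly}(n)$ that uses $\cN^{\otimes n}$ and $O(\Delta)$ noiseless qubits, and transmits $nI(R;B)-O(\Delta)$ coherent bits. It starts with $O(n^{1+\alpha})$ ebits, and returns all but at most $nH(R)+O(\Delta)$ of them. Its error is at most $n^{-K}$ on every input, possibly entangled with a reference, whose distribution in the computational basis is uniform.
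\end{lemma}
\begin{proof}
Let $d$ be the input dimension, and write $\sigma=\sum_{x\in\mathbb Z_d}p_x\ket x\bra x$. As before, we may assume that $p_x=k_x/2^s$ for integers $k_x$, with $s=\lceil\lg(dn)\rceil$. Let $\ket x\mapsto\ket{\vartheta_x}_{BE}$ be an isometric extension of $\cN$, and put $\ket\omega=\sum_x\sqrt{p_x}\ket x_R\ket{\vartheta_x}_{BE}$. We use two classical-quantum channels.
\begin{itemize}
\item The \emph{amplitude channel} maps $x\sim p$, viewed as a function of $s$ uniform bits, to $\vartheta_x^B$. Its Holevo information is $H(B)-\sum_xp_xH(\vartheta_x^B)$.
\item The \emph{phase channel} maps a uniform $z\in\mathbb Z_d$ to the state $\omega_{RB}$, rotated by $\ket x_R\mapsto e^{2\pi ixz/d}\ket x_R$. Its Holevo information is $H(R)+\sum_xp_xH(\vartheta_x^B)-H(RB)$.
\end{itemize}
These informations add up to $I(R;B)$. Take $\Psi$ from Theorem~\ref{thm:cq} for the first channel, and a code $u_2\mapsto z(u_2)\in\mathbb Z_d^n$ from the proof of Theorem~\ref{thm:classical}(a) for the second. The message is $u=(u_1,u_2)$, with $|u_1|=|m|$.

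A string $b\in\{0,1\}^{sn}$ determines an input $x\in\mathbb Z_d^n$. Numbering the preimages of $x$ gives an efficient bijection $b\leftrightarrow(x,j)$, where $0\le j<M_x=\prod_ik_{x_i}$. By Hoeffding's inequality, $|\lg M_x-n(s-H(R))|\le\Delta$ except with superpolynomially small probability. Put $t=\lfloor n(s-H(R))-2\Delta\rfloor$ and write $j=j_0+2^tj_1$ with $0\le j_0<2^t$. Up to a superpolynomially small error, the following holds. Given $x$, the numbers $j_0$ and $j_1$ are independent and uniform, and $j_1<\lfloor M_x/2^t\rfloor$ has $O(\Delta)$ bits.

The parties start with ebits in the state proportional to $\sum_{f,m}\ket{f,m}\ket{f,m}$. The sender replaces her $m$ by $m'=m+u_1$. She applies $\Psi$ and the bijection above in place, and obtains $(x,j_0,j_1,e)$. She multiplies by the phase $e^{2\pi i\,x\cdot z(u_2)/d}$, sends $x$ through $\cN^{\otimes n}$, and sends $j_1$ noiselessly. She keeps $u$, $j_0$ and $e$.

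The receiver runs the amplitude decoder with his copy of $f$, copies its answer, and runs it backwards. The branches $(u,f,m)$ are orthogonal and remain so, and $(f,m')$ is uniform. So this writes down $m'$, with squared error in norm at most twice the error probability of the code. He replaces his $m$ by $m+m'=u_1$, and converts $(f,m')$ to $(x,j_0,j_1,e)$ as the sender did.

Now the two copies of $(j_0,e)$ form ebits, in a product state with everything else. The receiver holds $x$ and both copies of $j_1$. He erases the latter by undoing the preparation of their uniform superposition. His copy of $x$, together with the channel outputs and environments, is then in the state $\ket\omega^{\otimes n}$ rotated by $z(u_2)$. That is, he holds the output of the phase channel. He decodes $u_2$ in the same coherent way, and undoes the rotation. The state $\ket\omega^{\otimes n}$ no longer depends on $u$, and is discarded.

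Both parties now hold $u$. The net number of ebits consumed is
\[ |f|+|m|-|e|-t=sn-t=nH(R)+O(\Delta). \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}(b)]
Apply Lemma~\ref{lem:father} with an optimal $\sigma$, dividing $N$ into powers of two as in part (a), and measure the coherent bits. We may assume $C_E(\cN)>0$, so that $\cN$ has two distinct output states. The noiseless qubits can then be teleported using a repetition code, at $O(\lg N)$ channel uses each.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quantum}]
Put $q=\frac12I(R;B)$ and $q'=\frac12I(R;E)=H(R)-q$. Then $q-q'=I_c(\sigma,\cN)$, which we may assume to be positive. If $q'=0$, the channel is perfectly correctable on the support of $\sigma$~\cite{SN96}, and the theorem is trivial. So let $q'>0$.

We first allow a noiseless side channel. Coherent teleportation~\cite{Har04} uses one ebit and two coherent bits to transmit a qubit, and leaves two ebits. The two transmitted bits are uniform whatever the qubit is. Combine this with Lemma~\ref{lem:father}, and use the side channel to make up all deficits and roundings. We obtain a \emph{run of length $n$}, which needs a stock of $O(n^{1+\alpha})$ ebits, transmits $qn$ qubits, and lowers the stock by at most $q'n$. It uses $O(n^{1/2+\alpha})$ side qubits, and has error at most $n^{-K}$ on every input.

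After $t$ channel uses we maintain a stock of at least
\[ \mathrm{st}(t)=\min\{(q-q')\,t,\ q'(N-t)\} \]
ebits. Start at $t=\lceil\sqrt N\rceil$, creating the initial stock through the side channel. At time $t$, make a run whose length $n$ is the largest power of two not exceeding $\min\{t,N-t\}^{1-\alpha}$. Stop when $N-t<\sqrt N$. For large $N$ the stock suffices for each run, since $n^{1+\alpha}\le\min\{t,N-t\}^{1-\alpha^2}$.

Of the $qn$ qubits of a run, use $\mathrm{st}(t+n)-\mathrm{st}(t)+q'n$ to create new ebits, and the rest for data. This number lies in $[0,qn]$, because the slope of $\mathrm{st}$ lies in $[-q',q-q']$. The changes in $\mathrm{st}$ telescope, so the number of data qubits is $(q-q')N-O(\sqrt N)$.

There are $O(N^\alpha)$ runs, each of length at least $N^{1/4}/2$. So the total error is an arbitrarily small power of $N$, and the side channel carries $O(N^{1/2+2\alpha})$ qubits. No message ever goes back to the sender. Her operations therefore form one encoding circuit, and those of the receiver form one decoding circuit.

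Finally we simulate the side channel. Since $I_c>0$, the quantum coding theorem~\cite{Dev05} shows that a constant number of uses of $\cN$ gives a qubit channel within any fixed diamond distance $\eps$ of the identity. One level of the five-qubit code replaces $\eps$ by $O(\eps^2)$. So $O(\lg\lg N)$ levels give any inverse polynomial error, with $\mathrm{polylog}(N)$ channel uses and gates per qubit. The total block length is $N+O(N^{1/2+3\alpha})$. Renaming $N$ and $\alpha$ completes the proof.
\end{proof}

\appendix
\section{Basic Rules for Encodings: Proof of Lemma~\ref{lem:rules}}\label{app:rules}

We use three exact constructions from~\cite{GSLW19}. Block-encodings can be multiplied and inverted, which gives products and adjoints. A linear combination with coefficients of total absolute value at most $1$ takes one controlled call per term. For a block-encoded Hermitian contraction $\tilde X$, the Chebyshev polynomial $T_k(\tilde X)$ takes $O(k)$ calls and reflections about the ancillas. Adding a control or a reflection changes the size of a nonempty circuit by at most a constant factor.

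\smallskip\noindent\underline{Products and shifts}. On the support we have $\tilde O\tilde O'-OO'=\tilde O(\tilde O'-O')+(\tilde O-O)O'$, and $O'$ maps supports to supports. So errors of contractions add, and $\cost(OO')\lesssim\cost(O)+\cost(O')$. An explicit contraction is exact, takes one unit, and can be omitted if the other circuit is empty. A scalar $r\le1$ multiplies the error by $r$, and hence the cost by $O(r)$. Shifting the index by $j$, with zeros outside $[-L,L]$, multiplies the error by at most $2^{-j/4}$.

\smallskip\noindent\underline{Linear combinations}. If $\sum_{k\ge1}|c_k|\le1$, then
\begin{equation}\label{eq:lcu}
\cost\Bigl(\sum_kc_kO^{(k)}\Bigr)\lesssim\sum_kk^2|c_k|\cost(O^{(k)}).
\end{equation}
Indeed, encode $O^{(k)}$ with error $\eps/(2k^2|c_k|)$, and omit the terms whose circuit is empty. If the right side is finite, only finitely many terms remain. Preparing their coefficients takes $O(1)$ gates per term.

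\smallskip\noindent\underline{Smooth functions}. Let $X$ be a Hermitian family of contractions, encoded with error $\eps$. Averaging with the adjoint makes $\tilde X$ Hermitian. Let $U_k$ be the Chebyshev polynomials of the second kind. The three-term recurrence gives
\[ T_k(\tilde X)-T_k(X)=U_{k-1}(\tilde X)(\tilde X-X)+2\sum_{j=1}^{k-1}U_{k-1-j}(\tilde X)(\tilde X-X)T_j(X) \]
on the support. Since $|U_j|\le j+1$ on $[-1,1]$, the error is at most $k^2\eps$. If the circuit for $X$ is empty, then $T_k(\tilde X)-T_k(0)=0$ needs no circuit either. Hence $\frac12(T_k(X)-T_k(0))$ has cost $\lesssim k^3\cost(X)$.

A smooth $\phi$ with $\phi(0)=0$ has an expansion $\sum_{k\ge1}c_k(T_k-T_k(0))$, whose coefficients decay faster than any power of $k$. By \eqref{eq:lcu},
\begin{equation}\label{eq:smooth}
\cost(\phi(X))\le C_\phi\cost(X)\qquad\text{whenever}\quad\sum_{k\ge1}|c_k|\le\tfrac12 .
\end{equation}

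\smallskip\noindent\underline{Doubling}. Fix a smooth function $\phi_0$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Let $\phi(x)=2x\,\phi_0(x/\theta)$. The derivative of $t\mapsto\phi(\cos t)$ is bounded, and is supported on a set of measure $O(\theta)$. By Parseval and Cauchy--Schwarz, $\sum_k|c_k|=O(\sqrt\theta)$. We fix $\theta$ so small that this is at most $\frac12$. Apply \eqref{eq:smooth} to $\frac12\left(\begin{smallmatrix}0&O\\O^\dagger&0\end{smallmatrix}\right)$ and take the off-diagonal block. This gives
\begin{equation}\label{eq:double}
\cost(O)\lesssim\cost(O/2)\qquad\text{whenever all }\|O_m\|\le\theta .
\end{equation}
A bounded number of doublings undoes any constant loss of normalization. Together with the preceding paragraphs, this proves the first sentence of the lemma and parts (a), (b) and (c).

\smallskip\noindent\underline{Sums}. For (d), consider the normalized tails
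\[ Z^{(i)}=\frac{\theta}{2^iM}\sum_{j\ge2^i-1}O^{(j)}. \]
Each tail is $O$ minus $2^i-1$ terms, so $\|Z^{(i)}_m\|\le\theta$. We have
\[ \tfrac14Z^{(i)}=\tfrac12Z^{(i+1)}+2^{-i-2}\sum_{2^i-1\le j<2^{i+1}-1}\frac{\theta O^{(j)}}M , \]
and the coefficients add up to $\frac34$. By \eqref{eq:lcu} and two applications of \eqref{eq:double}, there is a constant $C$ with
\[ \cost(Z^{(i)})\le C\cost(Z^{(i+1)})+C\,4^i\,2^{-2^i/4}\,c . \]
The tails vanish for large $i$. Therefore
\[ p(O)=\cost(Z^{(0)})\le c\sum_{i\ge0}C^{i+1}4^i\,2^{-2^i/4}\lesssim c . \]
This completes the proof. \qed

\end{document}
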